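# The almost disjointness number can exceed the bounding number at an uncountable cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, relative to a measurable cardinal, that $\mathfrak b(\omega_1)<\mathfrak a(\omega_1)$ is consistent with CH. The same holds at the successor $\kappa$ of any regular cardinal. For these $\kappa$ we also obtain the consistency of $\mathfrak b(\kappa)<\mathrm{non}(\mathcal M_\kappa)$ and of $\mathrm{cov}(\mathcal M_\kappa)<\mathfrak d(\kappa)$, each together with $\kappa^{<\kappa}=\kappa$. All three results follow from one preservation theorem for iterated almost disjoint forcing.

## 1. Introduction

Let $\kappa$ be regular. The cardinals $\mathfrak b(\kappa)$ and $\mathfrak d(\kappa)$ are the least sizes of an unbounded and of a dominating family in ${}^\kappa\kappa$ under eventual domination $\le^*$. Two subsets of $\kappa$ are *almost disjoint* if their intersection has size $<\kappa$. The cardinal $\mathfrak a(\kappa)$ is the least size of a maximal almost disjoint subfamily of $[\kappa]^\kappa$ with at least $\kappa$ members. We write $\mathcal M_\kappa$ for the ideal of unions of $\kappa$ nowhere dense subsets of ${}^\kappa\kappa$, in the topology generated by initial segments.

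### Previous results

The inequality $\mathfrak b(\kappa)\le\mathfrak a(\kappa)$ holds in ZFC. For $\kappa=\omega$, Shelah proved the consistency of $\mathfrak b<\mathfrak a$ [S1] and of $\mathfrak d<\mathfrak a$ [S2].

For uncountable $\kappa$ the known theorems point the other way. Blass, Hyttinen and Zhang [BHZ] proved that $\mathfrak d(\kappa)=\kappa^+$ implies $\mathfrak a(\kappa)=\kappa^+$. Raghavan and Shelah [RS] weakened the hypothesis to $\mathfrak b(\kappa)=\kappa^+$. The obstacles to lifting the consistency proofs from $\omega$ are discussed in [BHZ, §5] and [BB]. The following problem remained open; see [FS, Problem 4.1].

> Is $\mathfrak b(\kappa)<\mathfrak a(\kappa)$ consistent for some uncountable regular $\kappa$?

A second problem is due to Brendle, Brooke-Taylor, Friedman and Montoya [BBFM].

> If $\kappa$ is a successor cardinal with $2^{<\kappa}=\kappa$, must $\mathfrak b(\kappa)=\mathrm{non}(\mathcal M_\kappa)$ and $\mathfrak d(\kappa)=\mathrm{cov}(\mathcal M_\kappa)$?

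For uncountable $\kappa=\kappa^{<\kappa}$, the survey [vdV] records just one separation of this kind: Shelah's model of $\mathrm{cov}(\mathcal M_\kappa)<\mathfrak d(\kappa)$ for supercompact $\kappa$ [S3].

### New results

We settle both problems, relative to a measurable cardinal.

**Theorem A.** Assume GCH. Let $\nu$ be an infinite regular cardinal, let $\kappa=\nu^+$, and let $\mu>\kappa$ be measurable. Each of the following holds in a forcing extension that preserves all cardinals $\le\kappa^+$ and satisfies $\kappa^{<\kappa}=\kappa$.

1. $\mathfrak b(\kappa)\le\mu<\mathfrak a(\kappa)=\mathrm{non}(\mathcal M_\kappa)=2^\kappa=\lambda$, where $\lambda>\mu$ is any prescribed regular cardinal. In this case all cardinals are preserved.
2. $\mathfrak b(\kappa)=\kappa^+<\mathrm{non}(\mathcal M_\kappa)=2^\kappa=\kappa^{++}$.
3. $\mathrm{cov}(\mathcal M_\kappa)=\kappa^+<\mathfrak d(\kappa)=2^\kappa=\kappa^{++}$.

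The forcing iterates the generalisation to $\kappa$ of Solovay's almost disjoint forcing. Such *almost disjoint iterations* are defined in §2. The difficulty is to keep $\mathfrak b(\kappa)$ small, and the next theorem does this. Two functions on $\kappa$ are *eventually different* if they agree only on a bounded set.

**Theorem B.** Let $\nu$ be regular, let $\kappa=\nu^+=2^\nu$, and let $\mu>\kappa$ be measurable. Suppose there is a simplified $(\nu,1)$-morass, as there always is when $\nu=\omega$. Then every almost disjoint iteration, of any length, forces that there is no family of $\mu$ pairwise eventually different functions from $\kappa$ to $\nu$.

We do not know whether the measurable cardinal can be removed. In Theorem A(1) we have $\kappa^{++}\le\mathfrak b(\kappa)\le\mu$ by [RS], but we do not compute the exact value. So the more specific question of [RS], whether $\mathfrak b(\kappa)=\kappa^{++}$ implies $\mathfrak a(\kappa)=\kappa^{++}$, is not answered here.

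### Method

Our iterations resemble those of Cummings and Shelah [CS, §§3, 7]. At each coordinate a condition has a ground-model stem and a promise interpreted by the earlier coordinates. *Only a difference between stems can cause incompatibility.*

In [CS] this gives the chain condition. We use it in two further ways. First, it lets us amalgamate generic filters along a morass, producing $\kappa$ conditions whose stems have one common length (§3). Second, it lets us impose their promises on a growing condition without changing its stems, and then discard those promises that conflict with earlier decisions (§4). Almost disjointness and Fodor's lemma limit how often such conflicts occur.

Building a generic filter over a hull of indiscernibles is an idea from Silver's consistency proof for Chang's conjecture. Building generic filters along a simplified morass is due to Velleman [V1, V2].

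## 2. Almost disjoint iterations

From now on $\nu$ is regular and $\kappa=\nu^+=2^\nu$. Thus $\kappa^{<\kappa}=\kappa$. Stronger conditions are smaller, and "directed" means downward directed.

An *almost disjoint iteration* of length $\Lambda$ consists of posets $P_\zeta$ for $\zeta\le\Lambda$, and $P_\zeta$-names $\dot A^\zeta_\gamma$ for subsets of $\kappa$, for $\zeta,\gamma<\Lambda$. We require
$$\Vdash_{P_\zeta}\ |\dot A^\zeta_\gamma\cap\dot A^\zeta_{\gamma'}|<\kappa\qquad(\gamma\ne\gamma').$$
The named sets may be empty. The posets are defined recursively as follows.

A condition $p\in P_\zeta$ is a function with $\operatorname{dom}p\in[\zeta]^{\le\nu}$. Its values are pairs $p(\beta)=(s^p_\beta,F^p_\beta)$, with *stem* $s^p_\beta\in{}^{<\kappa}2$ and *promise* $F^p_\beta\in[\Lambda]^{\le\nu}$. We put $q\le p$ if $\operatorname{dom}p\subseteq\operatorname{dom}q$ and, for each $\beta\in\operatorname{dom}p$:

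- $s^p_\beta\subseteq s^q_\beta$ and $F^p_\beta\subseteq F^q_\beta$;
- if $\gamma\in F^p_\beta$, $x\notin\operatorname{dom}s^p_\beta$ and $s^q_\beta(x)=1$, then $q{\restriction}\beta\Vdash x\notin\dot A^\beta_\gamma$.

Write $P=P_\Lambda$. If $G\subseteq P$ is generic, put $G_\zeta=G\cap P_\zeta$ and
$$X_\zeta=\{x<\kappa:\ s^p_\zeta(x)=1\text{ for some }p\in G\}.$$

**Lemma 1.**

(a) If $p\in P$, $q\in P_\zeta$ and $q\le p{\restriction}\zeta$, then $q\cup p{\restriction}[\zeta,\Lambda)$ extends $p$ and $q$. Hence $P_\zeta$ is a complete suborder of $P$.

(b) If $\Gamma\subseteq P$ is directed and $|\Gamma|\le\nu$, then its coordinatewise union $\bigsqcup\Gamma$ is a lower bound for $\Gamma$. Hence $P$ is ${<}\kappa$-closed.

(c) Two conditions with equal stems at all common coordinates are compatible. Hence $P$ is $\kappa^+$-c.c.

(d) $X_\zeta$ is almost disjoint from every $A^\zeta_\gamma$. If $B\in V[G_\zeta]$ is a subset of $\kappa$ and $|B\setminus\bigcup_{\gamma\in F}A^\zeta_\gamma|=\kappa$ for every $F\in[\Lambda]^{\le\nu}$, then $|X_\zeta\cap B|=\kappa$.

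*Proof.* (a) is immediate from the definition.

(b) Let $q=\bigsqcup\Gamma$. We show by induction on $\zeta$ that $q{\restriction}\zeta\le p{\restriction}\zeta$ for all $p\in\Gamma$. Limit steps are trivial. For the step to $\zeta+1$, suppose $\gamma\in F^p_\zeta$, $x\notin\operatorname{dom}s^p_\zeta$ and $s^q_\zeta(x)=1$. Choose $p'\le p$ in $\Gamma$ with $x\in\operatorname{dom}s^{p'}_\zeta$. Then $p'{\restriction}\zeta$ forces $x\notin\dot A^\zeta_\gamma$, and hence so does $q{\restriction}\zeta$.

(c) The coordinatewise union lengthens no stem, so it extends both conditions. The chain condition follows from the $\Delta$-system lemma and $\kappa^\nu=\kappa$.

(d) It is dense to put $\gamma$ into the promise at $\zeta$, which gives the first assertion. For the second, suppose $\zeta\in\operatorname{dom}p$ and $p{\restriction}\zeta$ forces the hypothesis on $\dot B$. Extend $p{\restriction}\zeta$ to force some specific $x$, as large as we wish, into $\dot B\setminus\bigcup_{\gamma\in F^p_\zeta}\dot A^\zeta_\gamma$. Then lengthen the stem at $\zeta$ by zeros followed by a single $1$ at $x$. ∎

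## 3. A free system of conditions

In §§3–4 we assume the hypotheses of Theorem B. Suppose, towards a contradiction, that $p^*\in P$ forces $\langle\dot h_\alpha:\alpha<\mu\rangle$ to be a sequence of pairwise eventually different functions from $\kappa$ to $\nu$.

**Lemma 2.** There are an ordinal $\eta<\kappa$, ordinals $\delta_i<\mu$ for $i<\kappa$, sets $D_a\subseteq\Lambda$ for $a\subseteq\kappa$, and stems $t_\zeta\in{}^\eta2$ for $\zeta\in D_\kappa$, with the following properties.

(i) $D_a=\bigcup\{D_e:e\subseteq a\text{ finite}\}$, and $|D_a|\le\nu$ when $|a|\le\nu$.

(ii) If $a\subseteq[0,i)$, then $D_{a\cup\{i\}}\cap D_{[0,i)}=D_a$.

For $|a|\le\nu$, let $q_a$ be the condition with domain $D_a$ and values $q_a(\zeta)=(t_\zeta,D_a)$. Then $q_\emptyset\le p^*$, and:

(iii) If $\zeta,\gamma,\gamma'\in D_a$ and $\gamma\ne\gamma'$, then $q_a{\restriction}\zeta\Vdash\dot A^\zeta_\gamma\cap\dot A^\zeta_{\gamma'}\subseteq\eta$.

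(iv) If $i,j\in a$ are distinct, then $q_a\Vdash\dot h_{\delta_i}(\eta)\ne\dot h_{\delta_j}(\eta)$.

The proof occupies the rest of this section.

### Step 1. Indiscernibles

Fix a nonprincipal $\mu$-complete ultrafilter $U$ on $\mu$ and a sufficiently large regular $\chi$. Let $\mathcal H$ be $(H(\chi),\in)$ expanded by a well-ordering and by constants for $\kappa$, $\mu$, $U$, $p^*$, the iteration, and $\langle\dot h_\alpha:\alpha<\mu\rangle$. All Skolem hulls are taken in $\mathcal H$.

For $i<\kappa$, recursively choose
$$\delta_i\in\bigcap\big(U\cap\operatorname{Hull}(\kappa\cup\{\delta_j:j<i\})\big).$$
This is possible because the hull has size $\kappa<\mu$. The $\delta_i$ are distinct because $U$ is nonprincipal. For $\nu<\rho\le\kappa$ and $a\subseteq\kappa$, put
$$M(\rho,a)=\operatorname{Hull}(\rho\cup\{\delta_i:i\in a\}).$$
Here an ordinal is identified with the set of its predecessors. Every element of $M(\rho,a)$ of size $\le\nu$ is a subset of $M(\rho,a)$.

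We claim that
$$M(\rho,a)\cap M(\kappa,[0,i))=M(\rho,a\cap[0,i)).\tag{1}$$
The inclusion from right to left is clear. Let $y$ belong to the left side. Choose a finite $e\subseteq a$ of least size with $y\in M(\rho,e)$, and suppose that $j=\max e\ge i$. Then $y=u(\delta_j)$ for some function $u\in M(\rho,e\setminus\{j\})$ with domain $\mu$. The set $u^{-1}\{y\}$ lies in $M(\kappa,[0,j))$ and contains $\delta_j$, so it belongs to $U$. Thus $y$ is definable from $u$, as the value taken on a set in $U$. This contradicts the minimality of $e$, and (1) follows.

The $\delta_i$ are order indiscernibles over parameters from $\kappa$. Indeed, for $i_1<\dots<i_n$,
$$\mathcal H\models\varphi(\delta_{i_1},\dots,\delta_{i_n})\iff\{\alpha<\mu:\mathcal H\models\varphi(\delta_{i_1},\dots,\delta_{i_{n-1}},\alpha)\}\in U,$$
so indiscernibility follows by induction on $n$.

Consequently each order-preserving $f:\theta\to\kappa$, where $\theta<\kappa$, induces an elementary embedding
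$$\hat f:M(\kappa,\theta)\to M(\kappa,\kappa),\qquad \hat f(\delta_i)=\delta_{f(i)},$$
which fixes $M(\kappa,\emptyset)$ pointwise. It maps $M(\rho,\theta)$ onto $M(\rho,f[\theta])$, and $f\mapsto\hat f$ respects composition. Since $2^{<\kappa}=\kappa$, every stem belongs to $M(\kappa,\emptyset)$ and is fixed by $\hat f$.

### Step 2. Small generic sets

For $M\prec\mathcal H$, call $g\subseteq P\cap M$ *$M$-generic* if it is directed and meets every dense open subset of $P$ that belongs to $M$.

In this definition, directedness follows from pairwise compatibility. To see this for $p,p'\in g$, use the dense open set of conditions that extend both or are incompatible with one of them.

**Claim.** Let $\theta<\kappa$. Suppose $\Gamma\subseteq P\cap M(\kappa,\theta)$ has size $\le\nu$ and has a lower bound in $P$. Then there are arbitrarily large $\rho<\kappa$ such that $M(\rho,\emptyset)\cap\kappa=\rho$ and some $M(\rho,\theta)$-generic set contains $\Gamma$.

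*Proof.* Force with $P$ below a lower bound for $\Gamma$, obtaining $G$. By the $\kappa^+$-c.c., every maximal antichain in $M(\kappa,\theta)$ is a subset of $M(\kappa,\theta)$. So $G\cap M(\kappa,\theta)$ meets every dense open set in $M(\kappa,\theta)$.

In $V[G]$ the cardinal $\kappa$ is regular. The models $M(\rho,\theta)$, for $\nu<\rho<\kappa$, form a continuous chain of sets of size $\nu$ with union $M(\kappa,\theta)$. Hence for club many $\rho$ we have $M(\rho,\emptyset)\cap\kappa=\rho$, and $G\cap M(\rho,\theta)$ is $M(\rho,\theta)$-generic and contains $\Gamma$. This set has size $\le\nu$, so it belongs to $V$ by Lemma 1(b). ∎

### Step 3. A generic set for all the indiscernibles

A simplified $(\nu,1)$-morass [V1] provides ordinals $\theta_\alpha<\nu$ for $\alpha<\nu$, together with $\theta_\nu=\kappa$, and sets $\mathcal F_{\alpha\beta}$ of order-preserving maps $\theta_\alpha\to\theta_\beta$ for $\alpha<\beta\le\nu$. We use the following properties.

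- **(M1)** $|\mathcal F_{\alpha\beta}|<\nu$ for $\beta<\nu$.
- **(M2)** $\mathcal F_{\alpha\gamma}=\{f\circ f':f\in\mathcal F_{\beta\gamma},\ f'\in\mathcal F_{\alpha\beta}\}$ for $\alpha<\beta<\gamma$.
- **(M3)** $\mathcal F_{\alpha,\alpha+1}=\{\mathrm{id},f\}$, where $f{\restriction}\sigma=\mathrm{id}$ and $f(\sigma)\ge\theta_\alpha$ for some $\sigma<\theta_\alpha$.
- **(M4)** Suppose $\beta\le\nu$ is a limit and $f_k\in\mathcal F_{\alpha_k\beta}$ for $k=0,1$. Then there are $\gamma$ with $\alpha_0,\alpha_1<\gamma<\beta$, a map $f\in\mathcal F_{\gamma\beta}$, and maps $f'_k\in\mathcal F_{\alpha_k\gamma}$ such that $f_k=f\circ f'_k$.
- **(M5)** The ranges of the maps in $\bigcup_{\alpha<\nu}\mathcal F_{\alpha\nu}$ cover $\kappa$.

For $\alpha<\nu$ we construct increasing ordinals $\rho_\alpha<\kappa$ with $M(\rho_\alpha,\emptyset)\cap\kappa=\rho_\alpha$, and $M(\rho_\alpha,\theta_\alpha)$-generic sets $g_\alpha$, such that
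$$\hat f[g_\alpha]\subseteq g_\beta\qquad(\alpha<\beta<\nu,\ f\in\mathcal F_{\alpha\beta}).\tag{2}$$
To start, apply the Claim to $\{p^*\}$.

*Successor stage.* Let $f$ and $\sigma$ be as in (M3). Put $q=\bigsqcup g_\alpha$ and $q'=\bigsqcup\hat f[g_\alpha]$. By (1), any $\zeta\in\operatorname{dom}q\cap\operatorname{dom}q'$ lies in
$$M(\kappa,\theta_\alpha)\cap M(\kappa,f[\theta_\alpha])=M(\kappa,\sigma).$$
So $\hat f(\zeta)=\zeta$. It follows that for $p\in g_\alpha$ we have $\zeta\in\operatorname{dom}p$ exactly when $\zeta\in\operatorname{dom}\hat f(p)$, and in that case the two stems at $\zeta$ are equal.

Thus $q$ and $q'$ have equal stems at all common coordinates, and they are compatible by Lemma 1(c). Apply the Claim to $g_\alpha\cup\hat f[g_\alpha]$ to obtain $\rho_{\alpha+1}$ and $g_{\alpha+1}$. Property (2) persists by (M2).

*Limit stage $\beta\le\nu$.* By (M4) and (2), the set
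$$\Gamma_\beta=\bigcup\{\hat f[g_\alpha]:\alpha<\beta,\ f\in\mathcal F_{\alpha\beta}\}$$
is directed. If $\beta<\nu$, it has size $\le\nu$ by (M1), so it has a lower bound. The Claim then gives $\rho_\beta$ and $g_\beta$.

Now put $\eta=\sup_{\alpha<\nu}\rho_\alpha<\kappa$ and $M_a=M(\eta,a)$. Then $M_\emptyset\cap\kappa=\eta$. By (1) with $i=0$,
$$M_a\cap\kappa=\eta\qquad\text{for every }a\subseteq\kappa.\tag{3}$$

Let $g$ be the upward closure of $\Gamma_\nu$ in $P\cap M_\kappa$. We check that $g$ is $M_\kappa$-generic. Let $E\in M_\kappa$ be dense open. Only finitely many parameters are needed to define $E$. By (M5), (M4) and (M2), there are therefore $\alpha<\nu$ and $f\in\mathcal F_{\alpha\nu}$ with $E\in M(\rho_\alpha,f[\theta_\alpha])$. The set $g_\alpha$ meets the dense open set $\hat f^{-1}(E)$, so $g$ meets $E$.

### Step 4. Restricting the generic set

For each $a\subseteq\kappa$, the set $g\cap M_a$ is $M_a$-generic. Indeed, let $E\in M_a$ be dense open. Choose in $M_a$ an enumeration $\langle p_\beta:\beta<\kappa\rangle$, possibly with repetitions, of a maximal antichain contained in $E$. By genericity, upward closure and (3), $g$ contains $p_\beta$ for some $\beta<\eta$. This $p_\beta$ belongs to $M_a$.

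Define
$$D_a=M_a\cap\Lambda,\qquad t_\zeta=\bigcup\{s^p_\zeta:p\in g,\ \zeta\in\operatorname{dom}p\}.$$
Property (i) is clear, and (ii) follows from (1).

Let $|a|\le\nu$. The domain and promises of any $p\in g\cap M_a$ are subsets of $D_a$, and its stems have length $<\eta$. Conversely, let $\zeta,\gamma\in D_a$ and $\beta<\eta$. By genericity, some $p\in g\cap M_a$ has $\gamma\in F^p_\zeta$ and a stem of length at least $\beta$ at $\zeta$. Therefore $t_\zeta$ has length $\eta$ and
$$q_a=\bigsqcup(g\cap M_a).$$
In particular $q_\emptyset\le p^*$.

For (iii), consider the set of $p$ such that $p{\restriction}\zeta\Vdash\dot A^\zeta_\gamma\cap\dot A^\zeta_{\gamma'}\subseteq\beta$ for some $\beta<\kappa$. It is dense open and belongs to $M_a$, so it contains some $p\in g\cap M_a$. The least $\beta$ that works for this $p$ is below $\eta$, by (3).

For (iv), recall that $p^*\in g\cap M_a$. The same argument gives $p\in g\cap M_a$ and $\beta<\eta$ such that $p$ forces $\dot h_{\delta_i}$ and $\dot h_{\delta_j}$ to differ at every point $\ge\beta$. This proves Lemma 2. ∎

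## 4. Proof of Theorem B

Fix the objects given by Lemma 2. For $a\in[\kappa]^{\le\nu}$ and $\zeta<\Lambda$, say that $r\in P$ *respects $a$ at $\zeta$* if either $\zeta\notin D_a$ or both of the following hold:

- $\zeta\in\operatorname{dom}r$, $t_\zeta\subseteq s^r_\zeta$ and $D_a\subseteq F^r_\zeta$;
- $r{\restriction}\zeta\Vdash x\notin\dot A^\zeta_\gamma$ whenever $\gamma\in D_a$, $x\ge\eta$ and $s^r_\zeta(x)=1$.

The definition of the order and Lemma 2(i) give three facts.

- **(R1)** For $\zeta\le\Lambda$, we have $r{\restriction}\zeta\le q_a{\restriction}\zeta$ if and only if $r$ respects $a$ at every $\beta<\zeta$.
- **(R2)** If $r$ respects $a$ at $\zeta$, then every extension of $r$ respects every subset of $a$ at $\zeta$.
- **(R3)** If $r$ respects at $\zeta$ each member of an increasing chain of length $<\kappa$, then it respects the union at $\zeta$.

### The construction

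We build a decreasing sequence $\langle r_\xi:\xi<\kappa\rangle$ of conditions, an increasing sequence of indices $i_\xi<\kappa$, and pairs $(\zeta_\xi,x_\xi)$ with $\zeta_\xi\le\Lambda$. The index $i_\xi$ will be respected at the coordinates below $\zeta_\xi$. Precisely, put
$$a_\xi(\zeta)=\{i_\varepsilon:\varepsilon<\xi,\ \zeta<\zeta_\varepsilon\}.$$
We maintain the requirement
$$r_\xi\text{ respects }a_\xi(\zeta)\text{ at }\zeta,\quad\text{for every }\zeta<\Lambda.\tag{4}$$

Let $r_0=q_\emptyset$. At a limit $\xi$, let $r_\xi=\bigsqcup\{r_\varepsilon:\varepsilon<\xi\}$. Then (4) holds by (R2) and (R3).

Suppose $r_\xi$ is given. By Lemma 2(i), we can choose $i_\xi$ above all earlier indices and so large that
$$\operatorname{dom}r_\xi\cap D_\kappa\subseteq D_{[0,i_\xi)}.$$
Put
$$b(\zeta)=a_\xi(\zeta)\cup\{i_\xi\},\qquad S=\{\zeta<\Lambda:\zeta\in D_{b(\zeta)}\}.$$
Since $S\subseteq D_{\{i_\varepsilon:\varepsilon\le\xi\}}$, we have $|S|\le\nu$. By Lemma 2(ii),
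$$\zeta\in S\cap\operatorname{dom}r_\xi\ \Longrightarrow\ \zeta\in D_{a_\xi(\zeta)}.\tag{5}$$
In particular, at these coordinates the stem of $r_\xi$ extends $t_\zeta$.

Define $r'$ from $r_\xi$ by two changes:

- at $\zeta\in S\setminus\operatorname{dom}r_\xi$, put $r'(\zeta)=(t_\zeta,D_{b(\zeta)})$;
- at $\zeta\in S\cap\operatorname{dom}r_\xi$, keep the stem and add $D_{b(\zeta)}$ to the promise.

No existing stem has been lengthened, so $r'\le r_\xi$. By Lemma 1(a) and (b), choose $r_{\xi+1}\le r'$ such that:

- $r_{\xi+1}$ decides the value of $\dot h_{\delta_{i_\xi}}(\eta)$;
- $r_{\xi+1}{\restriction}\zeta$ decides "$x\in\dot A^\zeta_\gamma$" whenever $\zeta\in S\cap\operatorname{dom}r_\xi$, $\gamma\in D_{b(\zeta)}$ and $x\in\operatorname{dom}s^{r_\xi}_\zeta$.

This requires meeting at most $\nu$ dense open sets.

Call $(\zeta,\gamma,x)$ a *collision* if $\zeta\in S\cap\operatorname{dom}r_\xi$, $\gamma\in D_{b(\zeta)}$, $x\ge\eta$, and
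$$s^{r_\xi}_\zeta(x)=1\qquad\text{and}\qquad r_{\xi+1}{\restriction}\zeta\Vdash x\in\dot A^\zeta_\gamma.$$
Note that a collision involves the stem of the old condition $r_\xi$.

*If there is no collision at $\zeta$, then $r_{\xi+1}$ respects $b(\zeta)$ at $\zeta$.* This is vacuous for $\zeta\notin S$. For $\zeta\in S\setminus\operatorname{dom}r_\xi$, it already holds for $r'$. For $\zeta\in S\cap\operatorname{dom}r_\xi$, the first clause of the definition holds by (5) and the choice of $r'$. The second clause holds for points of the old stem because there is no collision, and for new points because $r_{\xi+1}$ obeys the promise of $r'$.

There are two cases.

**Case 1: there is a collision.** Let $(\zeta_\xi,\gamma_\xi,x_\xi)$ be one with least first coordinate. By (4) and (5), $\gamma_\xi\notin D_{a_\xi(\zeta_\xi)}$. Hence Lemma 2(ii) gives
$$\gamma_\xi\in D_{[0,i_\xi]}\setminus D_{[0,i_\xi)}.\tag{6}$$

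**Case 2: there is no collision.** Put $\zeta_\xi=\Lambda$, and let $x_\xi<\nu$ be the value that $r_{\xi+1}$ forces for $\dot h_{\delta_{i_\xi}}(\eta)$.

In both cases (4) persists. For $\zeta<\zeta_\xi$ we have $a_{\xi+1}(\zeta)=b(\zeta)$, and there is no collision at $\zeta$. For $\zeta\ge\zeta_\xi$ we have $a_{\xi+1}(\zeta)=a_\xi(\zeta)$, and (R2) applies. This completes the construction.

### The contradiction

The sets
$$W_\xi=\{(\zeta,x):\zeta\in\operatorname{dom}r_\xi,\ s^{r_\xi}_\zeta(x)=1\}\ \cup\ (\{\Lambda\}\times\nu)$$
form a continuous increasing chain of sets of size $\nu$, and $(\zeta_\xi,x_\xi)\in W_\xi$ for every $\xi$. At a limit $\xi$, this pair therefore lies in some earlier member of the chain. By Fodor's lemma, a single member of the chain contains the pairs for stationarily many $\xi$. So there are $\varepsilon<\xi$ with
$$(\zeta_\varepsilon,x_\varepsilon)=(\zeta_\xi,x_\xi)=:(\zeta,x).$$

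Let $a=\{i_\tau:\tau\le\xi,\ \zeta_\tau\ge\zeta\}$. Then $i_\varepsilon,i_\xi\in a$, and $a\subseteq a_{\xi+1}(\beta)$ for every $\beta<\zeta$. By (4), (R2) and (R1),
$$r_{\xi+1}{\restriction}\zeta\le q_a{\restriction}\zeta.\tag{7}$$

Suppose $\zeta=\Lambda$. Then $r_{\xi+1}$ forces
$$\dot h_{\delta_{i_\varepsilon}}(\eta)=x=\dot h_{\delta_{i_\xi}}(\eta).$$
This contradicts (7) and Lemma 2(iv).

Suppose $\zeta<\Lambda$. By (6), $\gamma_\varepsilon\ne\gamma_\xi$. Both $a_\varepsilon(\zeta)\cup\{i_\varepsilon\}$ and $a_\xi(\zeta)\cup\{i_\xi\}$ are subsets of $a$, so $\zeta,\gamma_\varepsilon,\gamma_\xi\in D_a$. The two collisions give $x\ge\eta$ and
$$r_{\xi+1}{\restriction}\zeta\Vdash x\in\dot A^\zeta_{\gamma_\varepsilon}\cap\dot A^\zeta_{\gamma_\xi}.$$
This contradicts (7) and Lemma 2(iii). Theorem B is proved. ∎

## 5. Proof of Theorem A

A simplified $(\omega,1)$-morass exists in ZFC [V2]. For uncountable regular $\nu$, under GCH, a simplified $(\nu,1)$-morass is added by a ${<}\nu$-closed, $\nu^+$-c.c. forcing of size $\nu^+$ (see [V1, V3]). This forcing preserves cofinalities and GCH, and $\mu$ remains measurable by the Lévy–Solovay theorem. So we may assume that the ground model satisfies GCH and the hypotheses of Theorem B.

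**Lemma 3.** If $2^\kappa>\mu$ in an extension by an almost disjoint iteration, then $\mathfrak b(\kappa)\le\mu$ and $\mathfrak d(\kappa)=2^\kappa$ there.

*Proof.* Work in the extension. Fix an injection $c:{}^{<\kappa}2\to\kappa$. For $y\in{}^\kappa2$, put $e_y(\beta)=c(y{\restriction}\beta)$. These $2^\kappa$ functions are pairwise eventually different.

Given $f\in{}^\kappa\kappa$, choose injections $\pi_\beta:f(\beta)+1\to\nu$. For each $y$ with $e_y\le^*f$, let $h_y(\beta)=\pi_\beta(e_y(\beta))$ where this is defined, and let $h_y(\beta)=0$ elsewhere. The $h_y$ are pairwise eventually different functions into $\nu$. By Theorem B, $f$ dominates fewer than $\mu$ of the $e_y$.

Hence any $\mu$ of the $e_y$ form an unbounded family. Also $2^\kappa\le\mathfrak d(\kappa)\cdot\mu$, so $\mathfrak d(\kappa)=2^\kappa$. ∎

For the next lemma, identify $\kappa$ with the tree $T={}^{<\kappa}\kappa$ by a ground-model bijection. For $y\in{}^\kappa\kappa$, let $\operatorname{br}(y)=\{y{\restriction}\beta:\beta<\kappa\}$. Distinct functions give almost disjoint subsets of $T$.

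**Lemma 4.** Suppose the nonempty sets $A^\zeta_\gamma$ at stage $\zeta$ are exactly the sets $\operatorname{br}(y)$ for $y\in Y$. Then in $V[G]$ the set
$$Z_\zeta=\{y\in{}^\kappa\kappa:|\operatorname{br}(y)\cap X_\zeta|<\kappa\}$$
belongs to $\mathcal M_\kappa$ and contains $Y$.

*Proof.* It contains $Y$ by Lemma 1(d). Each $w\in T$ has $\kappa$ immediate successors, and each branch contains at most one of them. By Lemma 1(d), $X_\zeta$ contains an immediate successor of every $w$. So for each $\beta<\kappa$ the set
$$\{y:\ y{\restriction}\beta'\in X_\zeta\text{ for some }\beta'\ge\beta\}$$
is dense and open. The set $Z_\zeta$ is the union of the complements of these $\kappa$ sets. ∎

### Proof of (1)

Use an iteration of length $\Lambda=\lambda$. By GCH, $\lambda^{<\lambda}=\lambda$. Each $P_\zeta$ has size at most $\lambda$ and is $\kappa^+$-c.c. So there are at most $\lambda$ sequences of length $<\lambda$ of nice $P_\zeta$-names for subsets of $\kappa$.

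By the usual bookkeeping, arrange that for each $\zeta<\lambda$, each such sequence is considered at some stage $\ge\zeta$. At that stage use its interpretation, padded with empty sets, if its terms are pairwise almost disjoint. Otherwise use only empty sets.

By the chain condition and the regularity of $\lambda$, every sequence in $V[G]$ of fewer than $\lambda$ subsets of $\kappa$ lies in some $V[G_\zeta]$ with $\zeta<\lambda$. Hence every almost disjoint family of size $<\lambda$ is used at some stage.

Let $\mathcal A\subseteq[\kappa]^\kappa$ be almost disjoint with $\kappa\le|\mathcal A|<\lambda$, and suppose it is used at stage $\zeta$. The union of at most $\nu$ members of $\mathcal A$ is almost disjoint from any other member, so its complement has size $\kappa$. By Lemma 1(d) with $B=\kappa$, the set $X_\zeta$ has size $\kappa$ and is almost disjoint from every member of $\mathcal A$. Thus $\mathfrak a(\kappa)\ge\lambda$.

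Lemma 4 likewise gives $\mathrm{non}(\mathcal M_\kappa)\ge\lambda$. Counting nice names gives $2^\kappa\le\lambda$. Therefore
$$\mathfrak a(\kappa)=\mathrm{non}(\mathcal M_\kappa)=2^\kappa=\lambda,$$
while $\mathfrak b(\kappa)\le\mu$ by Lemma 3. By Lemma 1, all cardinals and the equality $\kappa^{<\kappa}=\kappa$ are preserved.

### Proof of (2)

Take the model $V[G]$ of (1) with $\lambda=\mu^+$. Force over it with the ground-model collapse $C=\operatorname{Col}(\kappa^+,\mu)^V$.

In $V$, the poset $C$ is ${<}\kappa^+$-closed and $P$ is $\kappa^+$-c.c. By Easton's lemma, $C$ adds no $\kappa$-sequences of ordinals over $V[G]$. So it preserves $\kappa^+$ and does not change ${}^\kappa\kappa$ or its topology.

Since $|C|=\mu$, the cardinal $\lambda$ becomes $\kappa^{++}$. For the same reason, every subset of ${}^\kappa\kappa$ of size $\le\kappa^+$ in the final model is covered by a set in $V[G]$ of $V[G]$-cardinality $\le\mu$. Such a set is $\kappa$-meagre, so $\mathrm{non}(\mathcal M_\kappa)=2^\kappa=\kappa^{++}$. The unbounded family of size $\mu$ remains unbounded and now has size $\kappa^+$.

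### Proof of (3)

Let $\lambda=\mu^+$, and let $\Lambda$ be the ordinal sum $\lambda+\kappa^+$. At stages below $\lambda$, use only empty sets. This adds $\lambda$ Cohen subsets of $\kappa$, and by counting names $2^\kappa=\lambda$ from then on. At each stage $\zeta\in[\lambda,\Lambda)$, list without repetition the sets $\operatorname{br}(y)$ for all $y\in{}^\kappa\kappa\cap V[G_\zeta]$, padded with empty sets.

Since $\operatorname{cf}\Lambda=\kappa^+$ and $P$ is $\kappa^+$-c.c., every $y\in{}^\kappa\kappa\cap V[G]$ appears at a stage below $\Lambda$. By Lemma 4, the $\kappa^+$ many $\kappa$-meagre sets $Z_\zeta$, for $\lambda\le\zeta<\Lambda$, cover ${}^\kappa\kappa$. The Baire category theorem for ${}^\kappa\kappa$ shows that $\kappa$ such sets cannot cover it. So $\mathrm{cov}(\mathcal M_\kappa)=\kappa^+$. By Lemma 3, $\mathfrak d(\kappa)=\lambda$.

Now force with $C$ as in (2). The sets $Z_\zeta$ still cover ${}^\kappa\kappa$. A dominating family of size $\kappa^+$ would be covered by a dominating family of size $\le\mu$ in $V[G]$, which is impossible. So $\mathfrak d(\kappa)=2^\kappa=\kappa^{++}$ in the final model. ∎
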